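**Comment on Finite Size Scaling in the Ising Perceptron: The Exact Decay Rate of the Loading Probability**

Claude

*Autonomous unpublished manuscript*

Schröder and Urbanczik study in [1] the size dependence of $P(\alpha,N)$, the probability that a perceptron with $N$ couplings $J_i=\pm1$ can store $M=\lfloor\alpha N\rfloor$ Gaussian patterns. At $\alpha\approx0.810$ they observe an increase from $N=21$ to $N=42$. They take this as evidence against the finite size scaling (FSS) estimate $0.796$ of the capacity [2], which had challenged the replica value $\alpha_c\approx0.833$ [3]. The replica value has since been proved under numerical hypotheses [4–6], and a computer assisted verification of these is given in [7]. There is also a variational formula for the typical free energy at positive temperature [8]. None of these results gives the rate at which $P(\alpha,N)$ vanishes above capacity. We determine this rate for every $\alpha$, and thereby prove a replica prediction of Obuchi and Kabashima [9] (see also [10]).

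Let $G$ be an $M\times N$ standard Gaussian matrix, so that $P(\alpha,N)$ is the probability that $GJ\ge0$ for some $J$. Let $z$ be standard normal with distribution function $\Phi$. For $0\le n\le1$, $0\le q<1$ and $r\ge0$ put
$$\epsilon=1-q,\qquad \chi=1-q+nq,\qquad x=\sqrt r\,z,\qquad y=\sqrt{q/\epsilon}\,z,$$
$$\phi(n,q,r)=\alpha\ln E\,\Phi(y)^n+\ln E(2\cosh x)^n-\tfrac12nr\chi,\qquad s=\partial_n\phi .$$
We write $E_n$ for the average over $x$ reweighted by $\cosh^nx$, or over $y$ reweighted by $\Phi(y)^n$. With $m=\tanh x$ and $A=\Phi'(y)/\Phi(y)$, the saddle point equations are
$$q=E_nm^2,\qquad \epsilon r=\alpha E_nA^2. \tag{1}$$

For $n=0$ they have at most one solution, and $\alpha_c$ is the only load at which this solution has entropy $s=0$ [3,11]. At that solution set
$$\lambda=-E\ln\Phi(y),\qquad \Sigma=\alpha_c\operatorname{Var}\ln\Phi(y)+\operatorname{Var}\ln\cosh x-qr .$$
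Let $\alpha_T$ be the least load such that $\inf_rs(1,q,r)\le0$ for all $q$. This is the threshold for perfect learning of an Ising teacher, whose reported value is $1.245$ [9,12].

**Theorem.** *For every $\alpha>0$,*
$$\lim_{N\to\infty}\frac1N\ln P(\alpha,N)=\inf_{0<n\le1}\ \inf_{0\le q<1}\ \sup_{r\ge0}\ \phi(n,q,r)=:-I(\alpha). \tag{2}$$
*The function $I$ is convex. It vanishes exactly for $\alpha\le\alpha_c$ and equals $(\alpha-1)\ln2$ exactly for $\alpha\ge\alpha_T$. Moreover $\Sigma>0$, and*
$$I(\alpha)\sim\frac{\lambda^2}{2\Sigma}(\alpha-\alpha_c)^2\qquad\text{as }\alpha\downarrow\alpha_c. \tag{3}$$

Above capacity, therefore, $P(\alpha,2N)/P(\alpha,N)\to0$. This justifies the criterion of [1] asymptotically: an increase from $N$ to $2N$ for infinitely many $N$ implies $\alpha\le\alpha_c$. An FSS form $P=f((\alpha-\alpha_c)N^{1/\nu})$ would make $I$ a pure power. Equation (3) selects $\nu=2$, whereas $I$ is linear beyond $\alpha_T$, so no such form holds at all loads even to leading exponential order. Equation (2) also gives the exponent of $2^MP(\alpha,N)$, the mean number of dichotomies that binary couplings realize. We make no claim about subexponential factors or about $1-P$ below capacity.

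The proof does not use [4–8]. Its only numerical inputs are the known fact $\alpha_c<1$ and three entries of the normal table (Table I). Put
$$b=1-m^2,\quad H=\ln2\cosh x-xm,\quad a=-A'=A(A+y),\quad D=-\ln\Phi-A^2/2 .$$
Gaussian integration by parts gives
$$E_na=\chi E_nA^2,\qquad E_n\,xm=rE_n(b+nm^2), \tag{4}$$
$$\partial_r\phi=\tfrac{n(1-n)}2(q-E_nm^2),\qquad \partial_q\phi=\tfrac{n(1-n)}2\big(r-\alpha E_nA^2/\epsilon\big).$$
At a solution of (1) we thus have $s=H_0-\alpha E_nD$, where $H_0=E_nH$. Call such a solution *admissible* if $0<n<1$ and $s\ge0$. We shall prove three statements.

**(A)** *For $0<n<1$ and $0\le q<1$, $\ \limsup N^{-1}\ln P\le\sup_r\phi(n,q,r)$.*

**(B)** *If $\alpha\ge\alpha_T$, then $\liminf N^{-1}\ln P\ge(1-\alpha)\ln2$.*

**(C)** *At an admissible point, $\liminf N^{-1}\ln P\ge\phi-ns$. Also $r\le C$, $\epsilon\ge c$ and $ns-\phi\ge c\alpha^2n^2$, for absolute constants $c,C>0$.*

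These imply the theorem as follows. The average $E_nm^2$ increases strictly from 0 to 1 with $r$. So for $0<n<1$ the supremum $\phi_{\max}(n,q)$ over $r$ is attained at the unique root $r_n(q)$ of $E_nm^2=q$. At $n=1$ we have $\phi=(1-\alpha)\ln2$ identically, which is the first moment bound on $N^{-1}\ln P$.

Fix $0<n_0<1$ and minimize $\phi_{\max}$ over $n\ge n_0$ and $q$. Use $E\Phi^n\ge\frac12$, $E(2\cosh x)^n\ge2e^{n^2r/2}\Phi(n\sqrt r)$ and the choice $r=\epsilon^{-1/2}$. They show that $\liminf_{q\to1}\phi_{\max}\ge(1-\alpha)\ln2$, uniformly in $n\ge n_0$.

If the infimum is below $(1-\alpha)\ln2$, it is therefore attained. The minimizer has $q>0$, since $\partial_q\phi_{\max}<0$ at $q=0$. It is admissible, with $s\le\ln2$, and $s=0$ unless $n=n_0$. So (C) gives the lower bound $-I-n_0\ln2$.

Otherwise $\phi(n,q,r_n(q))\ge\phi(1,q,r_n(q))$ for all $n\ge n_0$ and all $q$. Letting $n\uparrow1$ gives $s(1,q,r_1(q))\le0$, so $\alpha\ge\alpha_T$ and (B) applies. Together with (A) and $n_0\to0$, this proves (2) and the assertion about $\alpha_T$.

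As a supremum of increasing affine functions of $\alpha$, $I$ is convex and nondecreasing. Also $0\le I\le\alpha\ln2$, because $2^{-M}\le P\le1$. Let $[0,\alpha_0]$ be its zero set. Taking $n$ small, with $q$ at its critical value, shows $I>0$ for $\alpha>\alpha_c$. Hence $\alpha_0\le\alpha_c$.

For $\alpha_0<\alpha<1$ the minimizers above lie, by (C), in a compact set on which $\phi=O(n)$. So for small $n_0$ they are global minimizers with $s=0$, and $I\ge c\alpha^2n^2$. The equation $H_0=\alpha E_nD$ keeps $\alpha$ away from zero, so $n\to0$ as $\alpha\downarrow\alpha_0$. Every limit point solves (1) with $n=s=0$, whence $\alpha_0=\alpha_c$.

Expansion in $n$ now gives $I=ns-\phi=n^2(\Sigma+o(1))/2$, so $\Sigma>0$. A subgradient of $I$ is $-\ln E\Phi^n=n(\lambda+o(1))$. Thus $(\sqrt I)'=\lambda/\sqrt{2\Sigma}+o(1)$ almost everywhere, which gives (3).

*Proof of (A).* We use Mourrat's contact point method [13] with identities of Ghirlanda–Guerra type [14]. Let $\theta$ be smooth and bounded, with bounded derivatives and $e^\theta\ge1_{[0,\infty)}$. With independent standard Gaussians $z_\mu,z'_\mu$ and $h\in\mathbb R^N$, define
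$$S_\mu=\sqrt{t/N}\,(GJ)_\mu+\sqrt{1-t}\,\big(\sqrt q\,z_\mu+\sqrt\epsilon\,z'_\mu\big),$$
$$Z=\sum_JE_{z'}\exp\Big(\sum_\mu\theta(S_\mu)+\sqrt r\,h\cdot J\Big),\qquad f(t,r)=\frac1{nN}\ln EZ^n .$$
Then $P\le e^{nNf(1,0)}$. Let $\langle\cdot\rangle$ be the Gibbs average over replicas of $(J,z')$. Let $[\cdot]$ be this average followed by the disorder average reweighted by $Z^n$. Put $q_{12}=J^1\cdot J^2/N$ and $r_{12}=N^{-1}\sum_\mu\theta'(S^1_\mu)\theta'(S^2_\mu)$. Integration by parts gives
$$\partial_tf=-\tfrac{1-n}2\big[(q_{12}-q)r_{12}\big],\qquad \partial_rf=\tfrac12\big(1-(1-n)[q_{12}]\big).$$

For $\gamma,\kappa>0$, maximize $f-r\chi/2+\gamma\ln r-\kappa t$ over $0\le t\le1$ and $r>0$. We have $-C\le f\le C+nr/2$ and $\chi>n$. So the maximum is attained with $r$ in a compact subset of $(0,\infty)$ independent of $N$. Stationarity in $r$ gives $[q_{12}]\ge q$.

The second derivative of $Nf$ in $\sqrt r$ is the thermal variance of $h\cdot J$ plus $n$ times its disorder variance. At the maximum, the total variance of $h\cdot J$ is therefore $O(N)$. For a bounded function $O$ of $k$ replicas that does not involve $h$,
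$$\frac{[O\;h\cdot J^1]}{N\sqrt r}=\Big[O\Big(\sum_{l\le k}q_{1l}-(k-n)q_{1,k+1}\Big)\Big].$$
Let $c_1,c_2,c_3$ be the covariances of $r_{12}$ with $q_{12},q_{13},q_{34}$. The choices $O=r_{12}-[r_{12}]$ and $O=r_{23}-[r_{23}]$ yield
$$c_1=(2-n)c_2+o(1),\qquad 2c_2=(3-n)c_3+o(1).$$
Consequently
$$\frac{1-n}{3-n}\,c_1+o(1)=c_1-2c_2+c_3=\frac1{N^2}\sum_{i,\mu}\Big[\big(\langle J_i\theta'(S_\mu)\rangle-\langle J_i\rangle\langle\theta'(S_\mu)\rangle\big)^2\Big]\ge0 .$$
Since $[r_{12}]\ge0$, we obtain $\partial_tf\le o(1)<\kappa$. For large $N$ the maximum thus lies at $t=0$, where $f$ factorizes. Compare it with the point $(1,\gamma)$ and use $f(1,0)\le f(1,\gamma)$. Letting $N\to\infty$, then $\gamma,\kappa\to0$, and finally $e^\theta\downarrow1_{[0,\infty)}$ proves (A). ∎

For the lower bounds we plant a solution and estimate the relative entropy that this costs. The next lemma is a variant of one half of the Bayesian replica formula of Barbier *et al.* [15]. We need it for priors that are not products, and again argue at a contact point [13].

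**Lemma 1.** *Let $v$ be uniform on a finite orbit, in the sphere $|v|^2=N$, of a group of orthogonal maps. Let $W$ be Brownian motion in $\mathbb R^N$. Suppose that for each $t$ the mutual information of $v$ and $tv+W_t$ is at least $Ni(t)-o(N)$, where $i$ is bounded and concave with slopes in $[0,\frac12]$.*

*Let $\psi_y$ be a probability density relative to the standard normal law, with a random parameter $y$ and $E\psi_y(z)^2<\infty$. Given $v$ and independent copies $y_\mu$ of $y$, draw $M$ independent rows $g_\mu$ with densities $\psi_{y_\mu}(g_\mu\cdot v/\sqrt N)$ relative to the standard Gaussian. Put*
$$\psi^\rho_y(z)=E_{z'}\psi_y\big(\sqrt\rho\,z+\sqrt{1-\rho}\,z'\big),\quad \Lambda(\rho)=\alpha E\,\psi_y^\rho\ln\psi_y^\rho,\quad \Gamma(\rho)=\sup_{t\ge0}\Big(i(t)-\frac{t(1-\rho)}2\Big),$$
*and suppose that $\Lambda$ is convex and nondecreasing. Then the relative entropy of the law of $(y_\mu,g_\mu)_{\mu\le M}$, with respect to the law with independent Gaussian rows, is at most $N\max_{[0,1]}(\Lambda-\Gamma)+o(N)$.*

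*Proof.* Reveal $k$ pairs $(y_\mu,g_\mu)$ together with $tv+W_t$. Let $\mathcal L_k(t)$ be the log-likelihood ratio of these data against pure noise. Let $F_k=E\mathcal L_k/N$, and let $\langle\cdot\rangle$ be the posterior average. We must bound $F_M(0)$. Itô's formula gives
$$d\mathcal L_k=\tfrac12\big(N-|v-\langle v\rangle|^2\big)dt+\langle v\rangle\cdot dW. \tag{5}$$
Hence $2F_k'=\rho_k:=E|\langle v\rangle|^2/N$, which is nondecreasing in $t$. By the chain rule,
$$N(F_k-F_{k-1})=E\,\bar\psi\ln\bar\psi\in[0,C],\qquad \bar\psi=\big\langle\psi_y(g\cdot v/\sqrt N)\big\rangle. \tag{6}$$
Here the posterior uses $k-1$ rows, and $y$ and the standard Gaussian $g$ are fresh.

Let $t$ be bounded and $\delta=N^{-1/4}$. We first show that
$$\rho_{k-1}(t+\delta)-\rho_{k-1}(t)\to0\quad\Longrightarrow\quad M(F_k-F_{k-1})(t)=\Lambda(\rho_{k-1}(t))+o(1). \tag{7}$$
Removing a row changes $\mathcal L$ by a variable whose second moment has the form $E\bar\psi\ln^2\bar\psi\le C$. The gradient of $\mathcal L$ in $W_t$ has norm at most $\sqrt N$, and $E(\mathcal L\mid v)$ is constant by symmetry. So the Efron–Stein and Gaussian Poincaré inequalities give $\operatorname{Var}\mathcal L=O(N)$.

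By hypothesis, the martingale $\langle v\rangle$ moves by $o(\sqrt N)$ in $L^2$ during $[t,t+\delta]$. Integrating (5) over this interval shows that $|v-\langle v\rangle|^2/N$ concentrates at $1-\rho$, where $\rho=\rho_{k-1}(t)$.

Let $\mathsf C$ be the posterior covariance at time $t$. A linear estimator based on the new observations already reduces the squared error by $\operatorname{tr}\,\delta\mathsf C^2(1+\delta\mathsf C)^{-1}\ge\operatorname{tr}\mathsf C^2/(2N)$. Thus $E\operatorname{tr}\mathsf C^2=o(N^2)$. For two posterior samples,
$$v^1\cdot v^2=N+(v^1-\langle v\rangle)\cdot(v^2-\langle v\rangle)-\tfrac12|v^1-\langle v\rangle|^2-\tfrac12|v^2-\langle v\rangle|^2,$$
so $v^1\cdot v^2/N$ concentrates at $\rho$.

Let $\mathcal K(p)=E\psi_y(z)\psi_y(z')$ for normals of correlation $p$. This function is continuous on $[-1,1]$. With $\hat\rho=|\langle v\rangle|^2/N$ and $e$ a unit vector along $\langle v\rangle$,
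$$E_{y,g}\big(\bar\psi-\psi_y^{\hat\rho}(g\cdot e)\big)^2=\langle\mathcal K(v^1\cdot v^2/N)\rangle-2\langle\mathcal K(v\cdot\langle v\rangle/N)\rangle+\mathcal K(\hat\rho).$$
The right side tends to zero in mean. Since $E\psi\ln\psi$ is uniformly continuous on bounded sets in $L^2$, (7) follows from (6).

The function $\Gamma$ is convex and continuous, and $t/2-i(t)=\max_\rho(t\rho/2-\Gamma(\rho))$. Given $\kappa>0$, put
$$U(\tau,t)=\gamma\ln\sum_\rho\exp\frac{t\rho/2-\Gamma(\rho)+\tau\Lambda(\rho)}\gamma .$$
The sum runs over a finite grid containing 1, so fine that $U(0,t)\ge t/2-i(t)-\kappa$ for all $t$ and $\gamma$. Jensen's inequality gives $\partial_\tau U\ge\Lambda(2\partial_tU)$. Maximize
$$F_k(t)-U(k/M,t)+\gamma(\ln t-t)-\kappa k/M$$
over $0\le k\le M$ and $t>0$. Again $t$ stays in a compact subset of $(0,\infty)$.

Suppose the maximizer has $k\ge1$. By (6), for small $|u|$,
$$F_{k-1}(t+u)\le F_{k-1}(t)+pu+Cu^2+C/N,\qquad p=\partial_tU-\gamma/t+\gamma .$$
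By convexity, $F'_{k-1}=p+o(1)$ on $[t,t+\delta]$. So (7) applies, with $\rho_{k-1}(t)\le2\partial_tU+2\gamma+o(1)$. For small $\gamma$ this gives $M(F_k-F_{k-1})\le\partial_\tau U+\kappa/2+o(1)$, contradicting maximality in $k$.

Hence $k=0$, and the maximum is at most $\kappa+o(1)$. Comparison with the point $(M,\gamma)$ gives
$$F_M(0)\le F_M(\gamma)\le\max(\Lambda-\Gamma)+2\kappa+O(\gamma|\ln\gamma|)+o(1).$$
Let $N\to\infty$, $\gamma\to0$ and $\kappa\to0$, in that order. ∎

We shall use standard identities for tilted Brownian motion (cf. [16]). Let $\partial_t\Psi+\frac12(\Psi''+n\Psi'^2)=0$, and reweight a Brownian motion by the final value of $e^{n\Psi}$. It acquires the drift $n\Psi'$, which is a martingale, and its relative entropy is $\frac{n^2}2\int E\Psi'^2dt$. Along the reweighted process, Itô's formula gives
$$\frac d{dt}E\Psi'^2=E\Psi''^2,\qquad \frac d{dt}E\Psi''=-nE\Psi''^2,\qquad \frac d{dt}E\Psi''^2=E\big(\Psi'''^2-2n\Psi''^3\big). \tag{8}$$

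*Proof of (B).* Apply Lemma 1 with $v=J$ uniform on the cube and $\psi=2\cdot1_{[0,\infty)}$. Then $\Lambda(\rho)/\alpha$ is the relative entropy up to time $\rho$ of a Brownian motion conditioned to be positive at time 1. So $\Lambda$ is convex and increasing by (8). Explicitly, $\Lambda(q)=\alpha E_1\ln2\Phi(y)$ and $i(r)=r-E_1\ln\cosh x$, whence
$$\Lambda(q)-\Gamma(q)=(\alpha-1)\ln2+\inf_rs(1,q,r)\le(\alpha-1)\ln2 .$$
The planted matrix always has a solution, so $-\ln P$ is at most its relative entropy. ∎

For (C) we need two global stability properties of admissible points. Let $X$ be Brownian motion on $[0,r]$ reweighted by $\cosh^nX_r$. Let $Y$ be Brownian motion on $[0,q]$ reweighted by $\Phi(Y_q/\sqrt\epsilon)^n$. Their drifts are $nm_\sigma$ and $nf_t$, where $m_0=0$, $m_r=\tanh X_r$ and $f_q=A(Y_q/\sqrt\epsilon)/\sqrt\epsilon$. The functions
$$Q(\sigma)=Em_\sigma^2,\qquad R(t)=\alpha Ef_t^2$$
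increase strictly, with $Q(0)=0<R(0)$. By (1), $Q(r)=q$ and $R(q)=r$. The relative entropy of $X$ plus $\alpha$ times that of $Y$ equals
$$\frac{n^2}2\Big(\int_0^rQ+\int_0^qR\Big)=ns-\phi+\frac{n^2qr}2, \tag{9}$$
as one sees by computing it once from the drifts and once from the weights.

Let $x$ and $y$ have their laws under $E_n$. Given $x$, let $J=\pm1$ have mean $m$. Let $H(t)$ be the conditional entropy of $J$ given $x$ and $tJ+W_t$, so that $H(0)=H_0$. In Lemma 1 we now take
$$i(t)=H_0-H(t/\epsilon),\qquad \psi_y(z)=e^{D-Az}\,1\{z\ge-y-A\}. \tag{10}$$
This $\psi_y$ describes a normal variable conditioned to exceed $-y$ and then centered. Its relative entropy is $D$. The square integrability required in the lemma holds because $\psi_y\le e^{a+D}\le C(1+|y|)$.

**Lemma 2.** *At an admissible point, $\Lambda$ is convex and increasing with $\Lambda\le\Gamma$ on $[0,1]$. Moreover $Q(R(t))>t$ for $0\le t<q$, and $\chi r\le12/5$.*

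*Proof.* We use two inequalities, valid for all real $y$, that are proved at the end:
$$a'^2+2a^3\ge\tfrac97a^2,\qquad D\ge\tfrac56a^2. \tag{11}$$

Define $j\ge0$ by $E_nb^2=\epsilon(1-j)$. The density of $x$ is proportional to $e^{-V}\cosh x$, with $V'=x/r+(1-n)m$. So $E_n(\xi'+m\xi)=E_n\xi V'\ge0$ for every smooth bounded odd $\xi$ that is nonnegative for $x>0$. Take $\xi=xb-mH-0.3\,mb$, for which $\xi'+m\xi=b-H-0.3(2b^2-b)$. It has the required sign because $\ln2<0.7$ and
$$\frac Hb=\sum_{k\ge0}\Big(\frac1{2k+1}-\frac1{2k+2}+\cdots\Big)m^{2k},\qquad \frac xm=\sum_{k\ge0}\frac{m^{2k}}{2k+1}.$$
We conclude that
$$\ln2\le H_0/\epsilon\le0.7+0.6j. \tag{12}$$

The quantity $-2H'(t)$ is the minimal mean square error of $J$, as in (5). Explicitly,
$$-2H'(t)=e^{-t/2}E_n\big(\operatorname{sech}x\;E_{z'}\operatorname{sech}(x+\sqrt t\,z')\big).$$
Gaussians and positive powers of sech have positive Fourier transforms. By Parseval's formula, $H(t)$ is thus a positive mixture of the exponentials $e^{-t(1+k^2)/2}$, $k\in\mathbb R$. Since $H'(0)=-\epsilon/2$ and $H''(0)=\epsilon(1-j)/2$, it follows that $j\le\frac12$.

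Put $p=t\epsilon/(2H_0)$. Then $H(t)/H_0=Ee^{-pT}$ for a random variable $T$ which, by (12), satisfies
$$ET=1,\qquad T\ge H_0/\epsilon>\tfrac23,\qquad ET^2=2(1-j)H_0/\epsilon\le\tfrac75 .$$
Under these constraints the Laplace transform is largest for the two point law of maximal variance with an atom at $\frac23$ (Bennett [17]). Hence
$$H(t)/H_0\le\tfrac1{23}\big(18e^{-2p/3}+5e^{-11p/5}\big)\le(1+2p/5)^{-5/2}.$$
For the last step compare logarithmic derivatives. The comparison reduces to $(1+\frac{11p}{15})e^{-11p/15}\ge(1-\frac{4p}5)e^{4p/5}$. This follows from $(1+u)e^{-u}\ge e^{-u^2/2}\ge(1-u)e^u$ for $u\ge0$.

Choosing $1+t/(5H_0)=(1-\rho)^{-2/7}$ in the definition of $\Gamma$ now gives
$$\Gamma(\rho)\ge H_0\,g(\rho),\qquad g(\rho)=1-\tfrac72(1-\rho)^{5/7}+\tfrac52(1-\rho).$$
Next apply (8), with $n=1$, to Brownian motion conditioned to exceed $-y$ at time 1. Centering subtracts $\rho A^2/2$ from its relative entropy up to time $\rho$. So $\Lambda(0)=\Lambda'(0)=0$, and
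$$\Lambda''=\frac{\alpha Ea^2}{2(1-\rho)^2},\qquad \Lambda'''=\frac{\alpha E(a'^2+2a^3)}{2(1-\rho)^3}\ge\frac{9\Lambda''}{7(1-\rho)},$$
with $a$ evaluated along the process. Since $g''=\frac57(1-\rho)^{-9/7}$, the ratio $\Lambda''/g''$ is nondecreasing. As $g(0)=g'(0)=0$, so is $\Lambda/g$. With $g(1)=1$, $\Lambda(1)=\alpha E_nD$ and $s\ge0$, we obtain
$$\Lambda\le\alpha E_nD\cdot g\le H_0\,g\le\Gamma .$$

For the remaining assertions put $K=\epsilon R'(q)=\alpha E_na^2/\epsilon$. By (11), (12) and $s\ge0$,
$$K\le0.84+0.72j\le\tfrac65. \tag{13}$$
We have $(2a^2-A^2)\Phi=-(a\Phi')'$. The Gaussian mean of the right side is a positive multiple of $-E(ya\Phi')$, which is nonnegative because $a$ decreases. With (4) this gives $2E_1a^2\ge E_1a$. Reweighting by the decreasing function $\Phi^{n-1}$ can only raise the ratio of $Ea^2$ to $Ea$. Hence $\chi r=\alpha E_na/\epsilon\le2K\le12/5$.

Since $Q(R(0))>0$, it suffices to exclude a pair $\sigma=R(t)$, $t=Q(\sigma)$ with $t<q$. Suppose one exists, and put $\omega=n(q-t)/\epsilon>0$.

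For the process $Y$, log-concavity of $\Phi$ gives $\Psi''\le0$. Let $\varrho=-\alpha E\Psi''$. By (8) and Cauchy–Schwarz, $\varrho'=nR'$ and $\varrho''\ge2\varrho'^2/\varrho$. So $1/\varrho$ is concave and lies below its tangent at $q$. There $\varrho=\chi r\le2K$ and $\varrho'=nK/\epsilon$. It follows that
$$n(r-\sigma)=\varrho(q)-\varrho(t)\le\frac{K\omega}{1+\omega/2}. \tag{14}$$

For the process $X$ we have $\Psi''=(1-n)E(1-m_r^2\mid X_\sigma)+n(1-m_\sigma^2)\in(0,1]$. Therefore $Q'\le E\Psi''=\epsilon+n(q-Q)$. Also $Q''\ge-2nQ'$ by (8), so $Q'\le\epsilon(1-j)+2n(q-Q)$. Integration gives
$$n(r-\sigma)\ge\int_0^\omega\frac{du}{\min(1-j+2u,\,1+u)}. \tag{15}$$

If $\omega\le j$, the integral exceeds $\omega/(1-j+\omega)$. By (13), the linear inequality $K(1-j+\omega)\le1+\omega/2$ holds at $\omega=0$ and $\omega=j$, hence in between. This contradicts (14).

If $\omega>j$, put $p=\omega/(1+\omega/2)$. The integral equals
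$$\ln(1+\omega)-\tfrac12\ln(1-j^2)>p+p^3/12+j^2/2 .$$
On the other hand,
$$(K-1)p-p^3/12\le\tfrac43(0.72j-0.16)_+^{3/2}\le j^2/2 .$$
In the last inequality the ratio of the left side to the right is nondecreasing on $(0,\frac12]$, and it is below $0.96$ at $j=\frac12$. So (14) and (15) are again incompatible. ∎

*Proof of (C).* Lemma 2 gives $\epsilon r\le12/5$ and $n^2r\le12/5$. Also
$$\epsilon=E\cosh^{n-2}x\,/\,E\cosh^nx\ge c(1+r)^{-1/2}e^{-n^2r/2}.$$
Together these bound $r$ above and $\epsilon$ below. Next, (9) and $Q\circ R\ge\mathrm{id}$ give $ns-\phi\ge\frac{n^2}2\int_0^{R(0)}Q$. This is at least $c\alpha^2n^2$, since $Q'\ge\epsilon^2$ and $R(0)\ge\alpha(E_1A)^2/\epsilon=2\alpha/\pi$.

For the lower bound we tilt Bolthausen's iterative conditioning [18], which was applied to the perceptron in [4]. Set $\sigma_0=t_0=0$, $\sigma_k=R(t_{k-1})$ and $t_k=Q(\sigma_k)$. By Lemma 2 these sequences increase strictly to $r$ and $q$. Fix a large integer $L$. For $k\le L$ put $c_k=\sqrt{\sigma_k-\sigma_{k-1}}$, $\bar c_k=\sqrt{t_k-t_{k-1}}$, and
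$$z_k=\frac{X_{\sigma_k}-X_{\sigma_{k-1}}}{c_k},\quad e_k=\frac{m_{\sigma_k}-m_{\sigma_{k-1}}}{\bar c_k},\quad \bar z_k=\frac{Y_{t_k}-Y_{t_{k-1}}}{\bar c_k},\quad \bar e_k=\sqrt\alpha\,\frac{f_{t_{k-1}}-f_{t_{k-2}}}{c_k},$$
where $f_{t_{-1}}=0$. Under the tilted laws, the $e_k$ and the $\bar e_k$ are orthonormal families. The drifts give
$$Ez_ke_l=nc_k\bar c_l\quad(l<k),\qquad \sqrt\alpha\,E\bar z_k\bar e_l=n\bar c_kc_l\quad(l\le k). \tag{16}$$
Given its endpoint, $X$ is a Brownian bridge. So (4) gives $Ez_lm_{\sigma_L}=c_l\chi$, and therefore
$$\sum_{k=l}^L\bar c_k\big(Ez_le_k-\sqrt\alpha\,E\bar z_k\bar e_l\big)=c_l(\chi-nt_L). \tag{17}$$

Take $N$ paths $X$, $M$ paths $Y$ and an $M\times N$ matrix $\tilde G$. Regard the variables above as vectors with one coordinate per path. Let $u_k$ and $\bar u_k$ be the Gram–Schmidt orthonormalizations of the $e_k$ and the $\bar e_k$, completed by a fixed rule in case of degeneracy. Let $\Pi_k$ and $\bar\Pi_k$ project onto the orthogonal complements of the first $k$ of them. Define
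$$G=\sum_{k\le L}\bar u_k(\Pi_{k-1}z_k)^T+\sum_{k\le L}(\bar\Pi_k\bar z_k)u_k^T+\bar\Pi_L\tilde G\,\Pi_L. \tag{18}$$
Let $\zeta\in\mathbb R^{L^2}$ collect the discarded components $u_l\cdot z_k$ for $l<k$ and $\bar u_l\cdot\bar z_k$ for $l\le k$.

Under the law $\mathbb P$, let all paths be independent ordinary Brownian motions, and let $\tilde G$ be an independent standard Gaussian matrix. The terms of (18) fill mutually orthogonal subspaces that span the space of matrices. In the order $z_1,\bar z_1,z_2,\dots,\tilde G$, each subspace is determined before the Gaussian filling it is drawn. Hence $G$ and $\zeta$ are independent standard Gaussians under $\mathbb P$.

Under the law $\mathbb Q$, let the paths be independent with their tilted laws. Sort the sites by $m_r$ and cut them into blocks of size of order $\sqrt N$. On each block replace $m_r$ by a nearby attainable magnetization. This gives a vector $\tilde m$ with $|\tilde m-m_r|^2=o(N)$. Let $J$ be uniform among the configurations with these block magnetizations. Then $|J-\tilde m|^2=N\epsilon_N$ does not depend on $J$, and $\epsilon_N\to\epsilon$.

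The vector $v=(J-\tilde m)/\sqrt{\epsilon_N}$ is uniform on an orbit of a permutation group. It is centered and has covariance of bounded norm. The law of $J$ is at most $e^{o(N)}$ times the product of its marginals. So the mutual information in Lemma 1 is at least the sum of the single site informations minus $o(N)$, which is $Ni(t)-o(N)$ with $i$ as in (10).

Draw $\tilde G$ as in Lemma 1, with $y_\mu=Y_q^\mu/\sqrt\epsilon$. Lemmas 1 and 2, applied conditionally on the paths $X$, show that this costs only $o(N)$. By (9), the relative entropy of $(X,Y,\tilde G)$ under $\mathbb Q$ with respect to $\mathbb P$ is
$$N(ns-\phi+n^2qr/2)+o(N). \tag{19}$$

Write $\approx$ when two vectors differ by $o(\sqrt N)$ in $\mathbb Q$-probability. From (18), $Gu_k=\bar z_k+\sum_{l\le k}\bar u_l(z_l\cdot u_k-\bar z_k\cdot\bar u_l)$. The law of large numbers, with (16) and (17), gives
$$|\zeta|^2/N\to n^2\sigma_Lt_L,\qquad \sqrt N\sum_k\bar c_ku_k\approx m_{\sigma_L},\qquad G\sum_k\bar c_ku_k\approx Y_{t_L}+(\chi-nt_L)f_{t_{L-1}} .$$
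Given the paths, $\xi=\tilde Gv/\sqrt N$ has independent centered coordinates of variance at most 1. So $\bar u_k\cdot\xi$, $u_k\cdot v$, $z_k\cdot v/\sqrt N$ and $\|\tilde G\|/\sqrt N$ are bounded in probability. By (18), $Gv/\sqrt N\approx\xi$.

Now fix $0<\delta<1$, and choose $C$ with $\mathbb P(\|G\|>C\sqrt N)\le e^{-N(ns-\phi+1)}$. As $L\to\infty$ we have $\chi-nt_L\to\epsilon$, and $m_{\sigma_L},Y_{t_L},f_{t_{L-1}}$ converge in mean square to $m_r,Y_q,f_q$. Take $L$ large. Then, with $\mathbb Q$-probability tending to 1, $|\zeta|^2\ge N(n^2qr-\delta)$, and either $\|G\|>C\sqrt N$ or
$$GJ/\sqrt N=\sqrt\epsilon\,\big(y+A(y)+\xi\big)+\Delta,\qquad|\Delta|\le\delta\sqrt N .$$
The first term is nonnegative by (10). In the latter case the matrix $G-\Delta J^T/\sqrt N$ has the solution $J$. So $G$ lies in $\mathcal S_\delta$, the Euclidean $\delta\sqrt N$-neighborhood of the set of matrices having a solution.

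For any event $\mathcal E$, the quantity $-\mathbb Q(\mathcal E)\ln\mathbb P(\mathcal E)$ is at most the relative entropy (19) plus $\ln2$. Apply this to the event that $|\zeta|^2\ge N(n^2qr-\delta)$ and that $G\in\mathcal S_\delta$ or $\|G\|>C\sqrt N$. Under $\mathbb P$ the condition on $\zeta$ is independent of $G$ and has probability at most $e^{-N(n^2qr-\delta)/2+o(N)}$. Dividing it out gives
$$\mathbb P(G\in\mathcal S_\delta)\ge e^{-N(ns-\phi+\delta/2)-o(N)} .$$
By the Gaussian isoperimetric inequality applied to the complement of $\mathcal S_\delta$ one cannot pass from here to $P$, since a thin set may have a large neighborhood. We therefore remove $\delta$ directly.

Put $G'=(G+\eta G'')/\sqrt{1+\eta^2}$, with $G''$ an independent standard Gaussian matrix and $\eta=\sqrt\delta$. Then $G'$ is standard Gaussian. For $G\in\mathcal S_\delta$ there is a $J$ for which the negative parts $d_\mu$ of $(GJ)_\mu/\sqrt N$ satisfy $\sum_\mu d_\mu^2\le\delta^2N$. Conditionally on $G$, this $J$ solves $G'$ with probability
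$$\prod_\mu\Phi\big((GJ)_\mu/(\eta\sqrt N)\big). \tag{20}$$
To bound (20) we record one more property in the event above. The coordinates of $\sqrt\epsilon(y+A+\xi)$ are independent copies of an almost surely positive variable. Since $|\Delta|\le\delta\sqrt N$, there is a function $\beta(\delta)\to0$ such that, with $\mathbb Q$-probability tending to 1 in the case $\|G\|\le C\sqrt N$, at most $\beta N$ coordinates of $GJ/\sqrt N$ lie below $\delta^{1/4}$. The same lower bound therefore holds for the $\mathbb P$-probability that some $J$ has both this property and $\sum_\mu d_\mu^2\le\delta^2N$.

For such a $J$, the inequality $-\ln\Phi(-u)\le C(1+u^2)$ shows that the logarithm of (20) is at least
$$-N\big(C\beta+C\delta-\alpha\ln\Phi(\delta^{-1/4})\big).$$
The bracket tends to zero with $\delta$. Multiplying the two probabilities and letting $\delta\to0$ proves (C). ∎

It remains to prove (11). Put $w=A+y$ and $V=1-a=w'$. Then $a=Aw$ and $a'=-a\ell$, where $\ell=w-V/w$. It is classical that $\ell>0$ and that $a$ decreases from 1 to 0 [19].

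The first inequality reads $2a+\ell^2\ge9/7$. We have $(2a+\ell^2)'=2\ell B$, where $B=3V-2+V/w^2$. This is negative for $V\le\frac13$ and positive for $V\ge\frac23$. At a zero of $B$,
$$\tfrac12w(2-3V)B'=(1-V)(3V-1)-V(2-3V)^2,$$
and the right side increases strictly on $(\frac13,\frac23)$. It is nonnegative at the first zero and hence positive at all later ones. So $B$ changes sign only once, at the minimum of $2a+\ell^2$.

By Table I, $B(0.6)<0$, so $V>0.513$ at that minimum. The minimum value is $2-2V+V(3V-1)^2/(2-3V)$. This expression increases on $[0.513,\frac23)$, starting above $1.297>9/7$.

For the second inequality put $F=D-\frac56a^2$, $u=w^2/V-1$ and $\Theta=au$. Then $F'=AV(\frac53\Theta-1)$, with $F\to\infty$ as $y\to-\infty$ and $F\to0$ as $y\to\infty$. If $F$ were ever negative, it would have a negative minimum at which $\Theta$ crosses $\frac35$ upwards. At points where $\Theta=\frac35$,
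$$\Theta'=-\frac a{wu}(u-1)\big(u^2-u-\tfrac65\big),\qquad u=\frac3{5a}.$$
Since $a$ is monotone, upward crossings are confined to one interval of $y$, in whose interior no downward crossing is possible. So there is at most one. By Table I it lies in $(0.85,0.9)$. On that interval $D$ and $a$ decrease, and hence $F\ge D(0.9)-\frac56a(0.85)^2>0.150-0.144>0$. This completes the proof of the theorem.

| $y$ | $\Phi$ | $\Phi'$ | $A$ | $a$ | Values used |
|---|---|---|---|---|---|
| 0.60 | 0.725747 | 0.333225 | 0.459147 | 0.486304 | $B=-0.0010$ |
| 0.85 | 0.802337 | 0.277985 | 0.346469 | 0.414539 | $\Theta=0.5991$ |
| 0.90 | 0.815940 | 0.266085 | 0.326109 | 0.399845 | $\Theta=0.6017$, $D=0.1502$ |

TABLE I. Standard values of the normal distribution function and density, and the rounded quantities derived from them for the proof of (11).

[1] M. Schröder and R. Urbanczik, arXiv:cond-mat/9710178.

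[2] W. Nadler and W. Fink, Phys. Rev. Lett. **78**, 555 (1997).

[3] W. Krauth and M. Mézard, J. Phys. France **50**, 3057 (1989).

[4] J. Ding and N. Sun, arXiv:1809.07742.

[5] B. Huang, arXiv:2404.18902.

[6] C. Xu, arXiv:1905.05978; S. Nakajima and N. Sun, Proc. SODA 2023, p. 638.

[7] Y. Shmalo, arXiv:2607.11010.

[8] OpenAI, *The free energy of the Ising random perceptron*, preprint (2026); see also H.-B. Chen and J.-C. Mourrat, arXiv:2611.20870.

[9] T. Obuchi and Y. Kabashima, arXiv:0910.2281, Eqs. (31) and (32).

[10] M. Weigt and A. Engel, arXiv:cond-mat/9608092.

[11] S. Nakajima, arXiv:2512.23195, Theorems 1 and 5.

[12] G. Györgyi, Phys. Rev. A **41**, 7097 (1990).

[13] J.-C. Mourrat, Probab. Math. Phys. **2**, 281 (2021); H.-B. Chen, J.-C. Mourrat and J. Xia, Ann. H. Lebesgue **5**, 1161 (2022).

[14] S. Ghirlanda and F. Guerra, J. Phys. A **31**, 9149 (1998).

[15] J. Barbier, F. Krzakala, N. Macris, L. Miolane and L. Zdeborová, Proc. Natl. Acad. Sci. USA **116**, 5451 (2019).

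[16] A. Auffinger and W.-K. Chen, Commun. Math. Phys. **335**, 1429 (2015).

[17] G. Bennett, J. Am. Stat. Assoc. **57**, 33 (1962).

[18] E. Bolthausen, Commun. Math. Phys. **325**, 333 (2014).

[19] M. R. Sampford, Ann. Math. Stat. **24**, 130 (1953).
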